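\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title[An Arnold stable flow which is unstable in $L^\infty$]{2D Euler equations on the sphere: an Arnold stable flow which is unstable in the uniform norm of vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lyapunov stability of the rigid rotation of an ideal fluid on the sphere is studied in the Yudovich class. This flow is stable in the $L^p$ norm of vorticity for every finite $p$. We prove that it is unstable for $p=\infty$: a smooth perturbation, arbitrarily small in the uniform norm, can carry a fluid particle from near one pole to near the other.
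\end{abstract}

\maketitle

\section{Introduction}

We study an ideal fluid on the unit sphere $\Sp\subset\mathbb{R}^3$. Its vorticity $\xi$ has zero mean and solves
\begin{equation}\label{eq:E}\tag{E}
\partial_t\xi+u\cdot\nabla\xi=0,\qquad u=K\xi=\nabla^\perp\Delta^{-1}\xi,\qquad \xi|_{t=0}=\xi_0 .
\end{equation}
The rigid rotation about the vertical axis is the steady solution $\xi=x_3$. It is the simplest flow to which Arnold's method \cite{Ar66} applies, since conservation of enstrophy and angular momentum gives
\[
\|\xi_t-x_3\|_{L^2}=\|\xi_0-x_3\|_{L^2}\quad\text{for every }t.
\]
Transport of vorticity gives $\|\xi_t-x_3\|_{L^\infty}\le 2+\|\xi_0-x_3\|_{L^\infty}$. By interpolation, a uniformly small perturbation stays small in $L^p$ for every finite $p$.

Our main result says that this fails for $p=\infty$, and that the constant $2$ is sharp.

\begin{thm}\label{thm:main}
For every $\delta\in(0,1)$ there exist a zero-mean $\xi_0\in C^\infty(\Sp)$ with $\|\xi_0-x_3\|_{L^\infty}\le\delta$, a time $T>0$ and a point $z\in\Sp$ such that the flow $\varphi_t$ of the solution of \eqref{eq:E} satisfies
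\[
x_3(z)\le-1+\delta,\qquad x_3(\varphi_T(z))\ge1-\delta .
\]
In particular, $\|\xi_T-x_3\|_{L^\infty}\ge2-3\delta$.
\end{thm}

There is no forcing in this statement. In the co-rotating frame, it says that the state of rest on a rotating planet is unstable: arbitrarily small relative vorticity can grow to almost twice the polar value of the Coriolis parameter.

Bounded vorticity is the classical uniqueness class for \eqref{eq:E} \cite{Yu63}, and the question of Lyapunov stability in its norm goes back to Yudovich \cite{Yu03}, see also \cite{DrEl23}. It is listed as open, for the flows covered by Arnold's theorem, in \cite[Section 4.3]{El25}. It is raised again by Elgindi and Huang \cite[Section 1.3]{ElHu26}, who point out that no steady state with non-constant vorticity is known to be stable in $L^\infty$. (If the steady vorticity has a jump, any displacement of the jump is of order one in $L^\infty$, so the interesting case is the continuous one.)

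The known instabilities of Arnold stable flows concern stronger norms, which detect filamentation \cite{Na91,Ko02,DrElJe24}; see \cite{AlSa26} for generic growth of the vorticity gradient. Filamentation does not require any particle to cross the level lines of the steady vorticity. In \cite{DrElJe24}, such crossings are a possibility that the proofs have to allow for. On the sphere, stability in integral norms is studied in \cite{Ta16,CoGe22,CaWa24}, and travelling waves close to the rigid rotation in \cite{Nu22}.

To our knowledge, Theorem \ref{thm:main} is the first example of a smooth Arnold stable flow on a compact surface which is unstable in $L^\infty$. It shows that Arnold's stability does not extend to the Yudovich norm in general. It does not decide whether some other non-constant steady state is stable in that norm. Our construction uses that the base flow is rigid, and it does not cover shear flows in flat domains.

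The proof is Lagrangian. We first construct a uniformly rotating solution, close to $x_3$ in $L^\infty$, whose separatrices form a connected web between the two polar regions. Its vorticity is a different function of the stream function in each cell, a freedom also exploited in \cite{ElHu26}. Its saddles have the logarithmic singularity of Bahouri and Chemin \cite{BaCh94}; see \cite{ElHu22} for steady states close to their example. We then steer a particle along a chain of separatrices, in the spirit of \cite{Ar64}, by means of small packets of vorticity and a Melnikov integral \cite{Me63}. The main difficulty is that the packets must all be present in the initial datum, and that the fluid they displace is itself a source of velocity.

Section \ref{sec:mot} describes the scales involved. In Section \ref{sec:not} we reduce the theorem to two propositions and estimate the Biot--Savart operator near a web. The steering of characteristics is carried out in Section \ref{sec:steer}, and the web is built in Section \ref{sec:web}. Section \ref{sec:back} concludes the proof. The Appendix treats a linear elliptic problem needed in Section \ref{sec:web}.

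\section{Motivations}\label{sec:mot}

This section is heuristic and is not used in the proofs. The perturbation has two parts, which live on very different scales.

\subsection{Cellular scale: the web}
A staircase with small steps is close to $x_3$ in $L^\infty$; such profiles are familiar in geophysics \cite{DrMc08}. Add a row of weak counter-rotating cells to each step. If the jumps lie exactly on the separatrices, the result can be steady in the rotating frame. A particle on the separatrices may then go anywhere, provided it receives a tiny push at each saddle.

\subsection{Corner scale: the pushes}
Suppose that the pushes have size about $e^{-L}$. Passing an ordinary saddle takes a time of order $L$. After many saddles, an exponentially growing error would no longer be small. At a Bahouri--Chemin corner the strain at distance $\rho$ is of order $\log(1/\rho)$, and the passage takes only a time of order $\log L$. The usual log-Lipschitz estimate allows errors to grow at rate $L$, which is still too fast. We prove that the rate is at most of order $L^{7/8}$. The total amplification is then $e^{o(L)}$, and each push can be chosen to dominate the effect of the earlier ones.

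A later push must also be inactive until it is needed. We store it in a thin double layer of vorticity lying along a separatrix, whose velocity across the streamlines nearly cancels. The cancellation stops when the layer reaches a corner and becomes round. The corners are made slower and slower along the path, so that each layer can wait on its own edge until the particle arrives.

\section{Notation and preliminaries}\label{sec:not}

We let $K$ vanish on constants. In the frame that moves with the rigid rotation, \eqref{eq:E} becomes
\begin{equation}\label{eq:R}\tag{R}
\partial_t\xi+u\cdot\nabla\xi=0,\qquad u=K(\xi-x_3).
\end{equation}
The change of frame does not affect the height of a particle, so we work with \eqref{eq:R}. For zero-mean $\xi_0\in L^\infty$ there is a unique solution $\xi_t=\xi_0\circ\varphi_t^{-1}$, where $\varphi_t$ is the measure-preserving flow of the log-Lipschitz field $u$; the theory of \cite{Yu63,MaPu94} applies without change on the sphere. We write $\lesssim$ for an inequality up to a constant, and $\asymp$ if it holds in both directions.

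\subsection{Reformulation of the problem}
Let $\psi$ be a function with bounded Laplacian, and put
\[
\bar u=\nabla^\perp\psi,\qquad \bar\xi=\Delta\psi+x_3,\qquad \W=\{\psi=0\},\qquad \Gamma_h=\{|\psi|=h\}.
\]
The critical points of $\psi$ on $\W$ are called \emph{vertices}. We denote by $d$ the distance to $\W$, by $\rho$ the distance to the set of vertices, and we set $\gamma=\rho\log(10/\rho)$.

\begin{definition}
We call $\psi$ a \emph{web} if the following hold for some small $h_0>0$.
\begin{itemize}
\item[(W1)] $\nabla\bar\xi$ is bounded on $\Sp\setminus\W$. If $z,z'$ are joined by a path in $\Sp\setminus\W$ on which $\psi$ oscillates by at most $h_0$, then $|\bar\xi(z)-\bar\xi(z')|\lesssim|\psi(z)-\psi(z')|$.
\item[(W2)] $\W$ consists of finitely many regular closed curves and arcs between vertices (\emph{edges}), which are $C^1$ up to their endpoints. At each vertex four edges meet at right angles, alternately incoming and outgoing for $\bar u$. On $\{|\psi|\le h_0\}$ we have $|\nabla\psi|\asymp\gamma$ and $|\psi|\asymp\gamma d$. For $0<h\le h_0$, the set $\Gamma_h$ is a union of a bounded number of uniformly Lipschitz graphs.
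\item[(W3)] Each vertex $c$ has a \emph{rate} $\kappa(c)>0$ with the following property. In a conformal chart centred and isometric at $c$, for every small $r$ there is a symmetric matrix $A(r)$ with eigenvalues $\pm\lambda(r)$, where $\lambda(r)/\log(1/r)\to\kappa(c)$ as $r\to0$, such that
\[
|\bar u(z)-\bar u(z')-A(r)(z-z')|\lesssim|z-z'|\log\frac{4r}{|z-z'|},\qquad |z|,|z'|\le r .
\]
\end{itemize}
\end{definition}

By (W1) and the usual singular integral estimate, $|\nabla^2\psi|\lesssim\log(10/d)$. By (W3), the time of flight along an edge, between a fixed interior point and the point at distance $r$ from the endpoint $c$, is
\begin{equation}\label{eq:flight}
\big(\kappa(c)^{-1}+o(1)\big)\log\log(1/r).
\end{equation}

We need to extend the time of flight to a neighbourhood $N_e=\{\operatorname{dist}(\cdot,e)<c_*\rho\}$ of an edge $e$, with $c_*$ small. Take a smooth function whose derivative along the closed edge does not vanish. Projection along its level lines gives a map $\pi:N_e\to e$ with $|z-\pi(z)|\lesssim d(z)$. The \emph{clock} $s(z)$ is the time of flight from a chosen point of $e$ to $\pi(z)$. Since $\bar u$ is log-Lipschitz, for $h\le h_0$ we have
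\begin{equation}\label{eq:clock}
|\nabla s|\lesssim\frac1\gamma,\qquad|\bar u\cdot\nabla s-1|\lesssim\frac{h\log(1/h)}{\gamma^2}\qquad\text{on }N_e\cap\{|\psi|\le h\}.
\end{equation}

Let $c_0,\dots,c_{n+1}$ be distinct vertices, and let $e_j$ be an edge oriented from $c_{j-1}$ to $c_j$. Denote by $e_j'$ the other edge entering $c_j$, and by $c_j'$ its origin. We call the path \emph{admissible} if $c_j'\ne c_j$ and
\begin{equation}\label{eq:adm}
\frac1{\kappa(c_j')}>\sum_{1\le i<j}\frac2{\kappa(c_i)},\qquad j=1,\dots,n .
\end{equation}
Theorem \ref{thm:main} will follow from the next two statements.

\begin{prop}\label{prop:steer}
Fix a web, an admissible path, an interior point $z_0$ of $e_1$, and $\delta>0$. There is a zero-mean $\xi_0$ with $\|\xi_0-\bar\xi\|_{L^\infty}\le\delta$ such that the characteristic of \eqref{eq:R} starting at $z_0$ comes within distance $\delta$ of $c_n$.
\end{prop}

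\begin{prop}\label{prop:web}
For every $\delta\in(0,1)$ there is a web with $\|\bar\xi-x_3\|_{L^\infty}\le\delta$ having an admissible path such that $x_3<-1+\delta$ on $e_1$ and $x_3(c_n)>1-\delta$.
\end{prop}

\subsection{The Biot--Savart kernel near a web}
The kernel of $K$ satisfies $|K(z,z')|\lesssim|z-z'|^{-1}$. In a stereographic chart containing $\{|\psi|\le h_0\}$ it is, up to conjugation, a smooth multiple of the Cauchy kernel plus a bounded kernel. By (W2), $\Gamma_h$ has length $O(r)$ in any disc of radius $r$, and $\rho\gtrsim h$ on $\Gamma_h$. With $d\ell$ the arc length, define on each $\Gamma_h$ the measure
\[
d\nu=\frac{d\ell}{\rho\,|\nabla\psi|}.
\]
The area element is then $\rho\,d\nu\,dh$, and
\begin{equation}\label{eq:nu}
\nu(\Gamma_h)\lesssim 1/h,\qquad\int_{\Gamma_h}\gamma\,d\nu\lesssim\log(1/h).
\end{equation}

\begin{lem}\label{lem:layer}
If $|f|\le1$ and $f$ is supported in $\{|\psi|\le h\}$, $h\le h_0$, then $\gamma|Kf|\lesssim h\log(1/h)$.
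\end{lem}

\begin{proof}
The points $z'$ within distance $h$ of $z$ or of a vertex contribute $O(h)$ to $Kf(z)$. By concavity of $\rho\mapsto\gamma$,
\[
\frac{\gamma(z)}{|z-z'|\gamma(z')}\lesssim\frac1{|z-z'|}+\frac1{\rho(z')}.
\]
The integral of the right-hand side over the remaining part of any level curve is $O(\log(1/h))$. We conclude by the coarea formula.
\end{proof}

We use David's theorem \cite{Da84}: on a curve whose length in every disc of radius $r$ is at most $Cr$, the truncated Cauchy integrals are bounded on $L^2$, with a norm depending only on $C$. By Calder\'on--Zygmund theory, their norm on $L^q$ is $O(q)$ for $q\ge2$. The sets $\Gamma_h\cup\Gamma_{h'}$ are contained in such curves, with uniform $C$.

\begin{lem}\label{lem:curve}
Let $q\ge4$ and $0<h'\le h_0/2$. For $f$ defined on $\Gamma_{h'}$ put
$\mathcal Tf(z)=\gamma(z)\int_{\Gamma_{h'}}K(z,\cdot)f\rho\,d\nu$. Then, for $h\in(0,h_0]$ different from $h'$,
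\[
\|\mathcal Tf\|_{L^q(\Gamma_h,\nu)}+\|\mathcal Tf\|_{L^4(\Sp)}\lesssim q\,\|f\|_{L^q(\Gamma_{h'},\nu)},
\]
with a constant independent of $q,h,h'$.
\end{lem}

\begin{proof}
The first bound says that $\varpi K\varpi^{-1}$ has norm $O(q)$ from $L^q(\Gamma_{h'},d\ell)$ to $L^q(\Gamma_h,d\ell)$, where $\varpi=\gamma(\rho\gamma)^{-1/q}$. Consider the dyadic block with $\rho\asymp2^{-k}$ at the target and $\rho\asymp2^{-l}$ at the source. If $|k-l|\le2$, its norm is $O(q)$ by David's theorem. Otherwise the kernel is $O(2^{\min(k,l)})$, and H\"older's inequality bounds the norm by
\[
C2^{-(l-k)/q}\quad\text{if }l>k,\qquad C(k-l)2^{-(k-l)/2}\quad\text{if }l<k .
\]
Summing over $k-l$ gives $O(q)$.

Integration in $h$ gives the $L^4$ bound on $\{|\psi|\le h_0\}$. Elsewhere the kernel is bounded, and we use H\"older's inequality together with $\|\rho\|_{L^{q/(q-1)}(\Gamma_{h'},\nu)}\lesssim q$.
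\end{proof}

\section{Steering of characteristics}\label{sec:steer}

Here we prove Proposition \ref{prop:steer}. The web and the path are fixed, and constants may depend on them. We take $L$ large and put
\[
p=L^{7/8},\qquad\tau=L^{1/6},\qquad a=e^{-\tau/10},\qquad r_j=\exp(-L+jL^{9/10}).
\]
What matters is that $L/p=o(\tau)$, $\tau^5=o(L)$ and $p\log L=o(L^{9/10})$.

\subsection{Estimates on the displaced fluid}
For a solution with initial datum $\bar\xi+\theta_0$, write $\theta_t=\theta_0\circ\varphi_t^{-1}$, so that
\[
u=\bar u+\tilde u+K\theta_t,\qquad\tilde u=K(\bar\xi\circ\varphi_t^{-1}-\bar\xi).
\]
Let $\eta_t=\psi\circ\varphi_t-\psi$. Let $D_t$ be the set of positions at time $t$ of the particles which have met $\W$ during $[0,t]$. On $D_t$ we have $|\psi|\le2\sup_{t'\le t}\|\eta_{t'}\|_{L^\infty}$.

\begin{lem}\label{lem:growth}
Suppose that up to time $t$ we have $\|\eta\|_{L^\infty}\le h_0/4$ and $K\theta=v+b$, where $v\cdot\nabla\psi=0$ and $v=0$ on $D$. Then, for constants $C,C_0$ depending only on the web,
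\[
\|\gamma\tilde u_t\|_{L^\infty}\le e^{CL/p}\Big(e^{-4L+C_0pt}+\int_0^te^{C_0p(t-t')}\|\gamma b_{t'}\|_{L^\infty}dt'\Big).
\]
\end{lem}

\begin{proof}
Split $\tilde u=u_D+u_R$, according to whether the vorticity lies in $D_t$ or not. On $D_t$ it is bounded. Outside $D_t$ it is $O(|\eta_t|\circ\varphi_t^{-1})$ by (W1), so $\|u_R\|_{L^\infty}\lesssim\|\eta_t\|_{L^4}$. Define
\[
N(h)=h^p\,\nu(D_t\cap\Gamma_h),\qquad M=\int_{D_t}\frac{|\psi|^{p-1}}\rho=\int N(h)\frac{dh}h,\qquad\mu^p=M+e^{-4Lp}.
\]
Particles enter $D_t$ only where the integrand of $M$ vanishes, so we may differentiate along characteristics. Since $|\psi|\lesssim\gamma\rho$,
\[
\dot M\lesssim\int_{D_t}\frac{|\psi|^{p-1}}\rho\log\frac{10}\rho+p\int_{D_t}\frac{|\psi|^{p-2}}\rho\,\gamma\big(|u_D|+|u_R|+|b|\big).
\]
The first integral is $O(L\mu^p)$, because $|\psi|\le e^{-5L}$ where $\rho\le e^{-3L}$.

For the term with $u_D$, decompose the source into level curves $\Gamma_{h'}$ and the target into level curves $\Gamma_h$. Apply H\"older's inequality and Lemma \ref{lem:curve}, with $q=2p$ if $h'<h$ and $q=p/2$ if $h'>h$. We get
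\begin{align*}
\int_{D_t}\frac{|\psi|^{p-2}}\rho\gamma|u_D|
&\lesssim\iint q\,N(h)^{1-\frac1q}N(h')^{\frac1q}\Big(\frac{h'}h\Big)^{1-\frac pq}\frac{dh}h\frac{dh'}{h'}\\
&\lesssim p\iint\big(N(h)+N(h')\big)\min\Big(\frac{h'}h,\frac h{h'}\Big)^{\frac12}\frac{dh}h\frac{dh'}{h'}\lesssim pM .
\end{align*}
For the other two terms, split the domain at $|\psi|=\mu$ and at $|\psi|=\mu e^{-5L/p}$ respectively. By \eqref{eq:nu} and $\mu\ge e^{-4L}$,
\[
\int_{D_t}\frac{|\psi|^{p-2}}\rho\gamma\lesssim\frac Lp\mu^{p-1},\qquad\int_{D_t}\frac{|\psi|^{p-2}}\rho\lesssim e^{5L/p}\mu^{p-1}.
\]
As $L/p\le p$, this proves
\[
\dot\mu\lesssim p\big(\mu+\|\eta_t\|_{L^4}\big)+e^{5L/p}\|\gamma b\|_{L^\infty}.
\]

Use Lemma \ref{lem:curve} again, now with $q=2p$ for $h'<\mu$ and $q=p/2$ for $h'>\mu$. By H\"older's inequality on each range,
\[
\|\gamma u_D\|_{L^4}\lesssim\int q\,N(h')^{\frac1q}(h')^{1-\frac pq}\frac{dh'}{h'}\lesssim p\mu .
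\]
Neither $\bar u$ nor $v$ changes $\psi$, so $\frac d{dt}\|\eta_t\|_{L^4}\lesssim p\mu+\|\eta_t\|_{L^4}+\|\gamma b\|_{L^\infty}$. By Gronwall's lemma, $\mu+\|\eta_t\|_{L^4}$ obeys the bound in the statement, and hence so does $u_R$.

Finally let $h=\mu e^{10L/p}$. We may assume $h\le h_0$, since $u_D$ is bounded. The part of $D_t$ in $\{|\psi|\le h\}$ contributes $O(Lh)$ to $\gamma|u_D|$, by Lemma \ref{lem:layer}. The rest has area $O(\mu^ph^{1-p})=O(e^{-10L})$, and contributes $O(e^{-5L})$.
\end{proof}

\subsection{The packets}
For $1\le j\le n$, let $\lambda_j\asymp L$ be the number $\lambda(r_je^{6\tau})$ given by (W3) at $c_j$, and let $R_j=\lambda_jr_j^2$. The $j$-th packet acts during a window $[t_j^-,t_j^+]$ of length $2\tau/\lambda_j$, defined as follows.
\begin{itemize}
\item $t_1^-$ is the time of flight along $e_1$ from $z_0$ to distance $r_1$ from $c_1$.
\item $t_{j+1}^--t_j^+$ is the time of flight along $e_{j+1}$ from distance $r_jae^\tau/L$ from $c_j$ to distance $r_{j+1}$ from $c_{j+1}$.
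\end{itemize}
By \eqref{eq:flight},
\[
t_j^\pm=\Big(\sum_{1\le i<j}\frac2{\kappa(c_i)}+\frac1{\kappa(c_j)}+o(1)\Big)\log L .
\]

Let $s_j$ be the clock of $e_j'$ which vanishes at distance $r_je^\tau$ from $c_j$. Fix a nonzero smooth $G\ge0$ supported in $[1,2]$. For $0\le t\le t_j^-$, in the part of $N_{e_j'}$ lying on one side of $e'_j$, put
\[
S_j=\lambda_j(s_j-t+t_j^-),\qquad q_j=|\psi|/R_j,
\]
\[
\Theta_j=\pm a\,G(S_j)G'(q_j),\qquad v_j=\pm aR_j\,G(S_j)G(q_j)\frac{\nabla^\perp|\psi|}{|\nabla\psi|^2},
\]
and extend $\Theta_j,v_j$ by zero. The sign is the same in both, and will be chosen in Lemma \ref{lem:turn}.

Admissibility enters at this point. By \eqref{eq:flight} and \eqref{eq:adm}, the flight along $e_j'$ from distance $e^{-L/2}$ from $c_j'$ to $\{s_j=0\}$ lasts longer than $t_j^-$. Therefore, for a constant $c>0$ and $0\le t\le t_j^-$,
\begin{equation}\label{eq:far}
\rho\gtrsim\min\big(e^{-L/2},\,r_je^{\tau+cL(t_j^--t)}\big)\qquad\text{on }\{0\le S_j\le3,\ q_j\le3\}.
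\end{equation}
In particular, this set lies well inside $N_{e_j'}$.

We take $\theta_0=\sum_j\Theta_j(0)$ minus its mean, so that $\|\theta_0\|_{L^\infty}\lesssim a$, and we write $\theta_j(t)=\Theta_j(0)\circ\varphi_t^{-1}$. Let $v(t)$ be the sum of the $v_j(t)$ with $t<t_j^-$. The errors are measured by
\[
E(t)=e^{-5L/2+2C_0pt}+\sum_{j:\,t<t_j^-}ar_j^2e^{-2\tau-cL(t_j^--t)}+\sum_{j:\,t\ge t_j^-}ar_j^2e^{2C_0p(t-t_j^-)} .
\]
The function $e^{-2C_0pt}E(t)$ is nondecreasing. By the choice of $r_j$,
\begin{equation}\label{eq:env}
E(t)\le
\begin{cases}
2ar_j^2e^{-2\tau},& t<t_j^-,\\
2ar_j^2e^{2C_0p(t-t_j^-)},& t_j^-\le t\le t_j^++1 .
\end{cases}
\end{equation}
In particular $E\le ar_j^2e^{o(\tau)}$ during the $j$-th window.

\begin{lem}\label{lem:boot}
For $0\le t\le t_n^+$ and any choice of signs,
\begin{equation}\label{eq:boot}
\gamma|u-\bar u-v|\le e^{\tau/20}E(t),\qquad 2|\eta_t|\le e^{\tau/20}E(t).
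\end{equation}
Moreover, during $[0,t_j^-]$ the functions $S_j$ and $q_j$ vary by at most $e^{-\tau}$ along any characteristic which meets the support of $\Theta_j$.
\end{lem}

\begin{proof}
We assume the first inequality on $[0,t)$ and improve it at time $t$. This suffices, since $E$ and $v$ are right-continuous. The second inequality follows by integration, because $\int_0^tE\lesssim E(t)/p$. By \eqref{eq:env}, $v$ then vanishes on $D_t$. Note also that the $v_j$ have disjoint supports. We claim that $b=K\theta-v$ satisfies
\begin{equation}\label{eq:b}
\gamma|b|\le L^CE .
\end{equation}

If $t\ge t_j^-$, then $|\theta_j|\lesssim a$ and $|\psi|\le2R_j+e^{\tau/20}E$ on its support. As $ae^{\tau/20}\le1$ and $aR_j\lesssim LE$, Lemma \ref{lem:layer} gives $\gamma|K\theta_j|\lesssim L^2E$.

Let now $t<t_j^-$. On the set in \eqref{eq:far} we have $aR_j^2/\gamma^2\lesssim L^2E$. We also have $|v_j|\lesssim aR_j/\gamma$ and $e^{\tau/20}E\le R_j$. By \eqref{eq:clock}, along a characteristic in this set,
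\[
|\dot S_j|\lesssim\frac{L^2R_j}{\gamma^2}\lesssim\frac{L^4E}{aR_j},\qquad|\dot q_j|\lesssim\frac{e^{\tau/20}E}{R_j}\le\frac E{aR_j}.
\]
Together with \eqref{eq:env}, this proves the last assertion of the lemma. It also gives $|\theta_j-\Theta_j|\lesssim L^4E/R_j$. On the support of $v_j$ we have $|\nabla^2\psi|\lesssim L$ and $|\nabla S_j|\lesssim L/\gamma$, whence
\[
|\operatorname{curl}v_j-\Theta_j|+|\operatorname{div}v_j|\lesssim aLR_j/\gamma^2\lesssim L^3E/R_j .
\]
Thus the curl and the divergence of $K\theta_j-v_j$ are, up to a constant, functions of size $O(L^4E/R_j)$ supported in $\{|\psi|\le3R_j\}$. The Hodge decomposition and Lemma \ref{lem:layer} give \eqref{eq:b}.

By Lemma \ref{lem:growth} and the monotonicity of $e^{-2C_0pt}E$, we conclude that
\[
\gamma|u-\bar u-v|\le L^Ce^{CL/p}E=e^{o(\tau)}E .\qedhere
\]
\end{proof}

\subsection{The Melnikov method at a corner}
Fix $j$. Take the chart of (W3) at $c_j$, rotated so that $A(r_je^{6\tau})=\operatorname{diag}(-\lambda_j,\lambda_j)$. In this subsection lengths are divided by $r_j$, points are $z=(X,Y)$, and time is
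\[
\sigma=\lambda_j(t-t_j^-)-\tau\in[-\tau,\tau].
\]
In the disc $|z|\le e^{6\tau}$, where $v=0$, characteristics solve
\begin{equation}\label{eq:ode}
\frac{dz}{d\sigma}=(-X,Y)+W(z)+U(\sigma,z),\qquad|W(z)-W(z')|\lesssim\frac\tau L|z-z'|+e^{-6\tau},
\end{equation}
with $W(0)=0$ and $U=(u-\bar u)/(\lambda_jr_j)$. For $|z|\ge e^{-3\tau}$, the function $\Psi=\psi/R_j$ satisfies
\begin{equation}\label{eq:Psi}
|\Psi|=|XY|+O(\tau|z|^2/L),\qquad|\nabla\Psi|\asymp|z|,\qquad|\Psi|\asymp|z|\,d .
\end{equation}
Hence the incoming edges follow the $X$-axis, and the outgoing edges follow the two halves of the $Y$-axis, up to an angle $O(\tau/L)$.

Put $\beta=e^{-1.02\,\tau}$ and $\omega=a\tau^2/L$. By \eqref{eq:env} and \eqref{eq:boot},
\begin{equation}\label{eq:crude}
|z|\,|U|\le e^{-\tau/25},
\end{equation}
and at time $\sigma=-\tau$ the set $D$ and the supports of the $\theta_i$, $i<j$, lie in $\{|\Psi|\le\beta^2\}$.

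We first follow a particle of the $j$-th packet. By Lemma \ref{lem:boot} it starts close to $e_j'$, with $X=X_0e^\tau$ and $|\Psi|=q$, where $|X_0|\asymp q\asymp1$. By \eqref{eq:crude}, $|\Psi|$ changes by $O(\tau e^{-\tau/25})$. So $|z|\gtrsim1$ and $|W|+|U|\lesssim\tau|z|/L$ along its trajectory. From \eqref{eq:ode} and \eqref{eq:Psi} we get, for $\sigma$ below any fixed constant,
\begin{equation}\label{eq:packet}
X=X_0e^{-\sigma}\big(1+O(\tau^2/L)\big),\qquad|Y/X|=qX_0^{-2}e^{2\sigma}+O(\tau^2/L).
\end{equation}
Once $|Y|\ge2|X|$, this inequality persists and $|Y|\asymp e^\sigma$. The packet therefore lies in $\{|z|\asymp e^{|\sigma|},\ d\lesssim e^{-|\sigma|}\}$. If $U_j$ denotes the planar Biot--Savart field of $\theta_j/\lambda_j$, it follows that
\begin{equation}\label{eq:Uj}
|U_j|\lesssim\frac aL(1+|\sigma|)e^{-|\sigma|}.
\end{equation}

\begin{lem}\label{lem:local}
For $|\sigma|\le\tau$ and $|z|\le e^{3\tau}$,
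\[
|U-U_j|\lesssim\frac{\tau^2}L\,\mathcal U,\qquad\text{where }\ \mathcal U=\frac{\beta^2}{|z|+\beta}+\omega e^\sigma .
\]
In particular $|U|\le\mathcal U$.
\end{lem}

\begin{proof}
For $e^{3\tau}\le|z|\le e^{6\tau}$, the bound $|U|\le\mathcal U/2$ follows from \eqref{eq:crude}. For smaller $|z|$ it follows from \eqref{eq:Uj} and the estimate to be proved. By continuity, we may therefore assume $|U|\le\mathcal U$ at earlier times.

Let $\mathcal S$ be the part of $D\cup\bigcup_{i<j}\operatorname{supp}\theta_i$ contained in the disc $|z|\le2e^{3\tau}$ at time $\sigma$. A particle of $\mathcal S$ had $|\Psi|\le\beta^2$ at some time in $[-\tau,\sigma]$. Solving \eqref{eq:ode} backwards gives
\[
|z(\sigma')|\lesssim e^{\sigma-\sigma'}\big(|z(\sigma)|+\beta+\omega e^\sigma\big),\qquad\sigma'\le\sigma .
\]
Since $|d\Psi/d\sigma|\lesssim(|z|+\beta)\,\mathcal U$, we obtain $|\Psi|\lesssim\tau\beta^2+\tau\omega e^\sigma(|z|+\beta+\omega e^\sigma)$ on $\mathcal S$. Using \eqref{eq:Psi} if $|z|\ge\beta+\omega e^\sigma$, and $d\le|z|$ otherwise, we find
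\[
\mathcal S\subset\Big\{d\lesssim\frac{\tau\beta^2}{|z|+\beta}\Big\}\cup\big\{d\lesssim\tau\omega e^\sigma\big\}.
\]
The first set has area $O(\tau\beta^2)$ in each dyadic annulus, and the second is a strip around the edges. Only $O(\tau)$ dyadic scales lie between their thickness and $e^{3\tau}$. Hence $\int_{\mathcal S}|z-z'|^{-1}dz'\lesssim\tau^2\,\mathcal U(z)$. The planar field $U_{\mathcal S}$ generated by $\bar\xi\circ\varphi_t^{-1}-\bar\xi+\sum_{i<j}\theta_i$ on $\mathcal S$, divided by $\lambda_j$, is therefore $O(\tau^2\mathcal U/L)$.

In the disc of radius $2e^{3\tau}$ the later packets vanish, the remaining part of $\xi-\bar\xi$ is $O(e^{-L})$, and the conformal factor is $1+O(e^{-L/2})$. So $U-U_j-U_{\mathcal S}$ is harmonic there, up to an error $O(e^{-L/3})$. On the circle $|z|=e^{3\tau}$ both $U$ and $U_j$ are $O(e^{-3\tau})$. By the maximum principle, $|U-U_j-U_{\mathcal S}|\lesssim\tau^2\omega e^\sigma/L$ inside this circle.
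\end{proof}

\begin{lem}\label{lem:turn}
The sign of $\Theta_j$ can be chosen, in terms of the web and the path only, so that the following holds. Any particle which at time $\sigma=-\tau$ lies in $N_{e_j}$, with $|z|\asymp1$ and $|\Psi|\le\beta^2$, lies at time $\sigma=\tau$ in $N_{e_{j+1}}$, with $|z|\asymp ae^\tau/L$.
\end{lem}

\begin{proof}
Let $\bar z$ be a trajectory of the steady field on $e_j$ such that $\zeta=z-\bar z$ is $O(\beta^2)$ at time $-\tau$. Then $|\bar z|\asymp e^{-\tau-\sigma}$. From \eqref{eq:ode} and $|U|\le\beta+\omega e^\sigma$ we get $|\zeta|\lesssim e^{\sigma-\tau/50}$. Thus $|z|\asymp e^{-\tau-\sigma}$ for $\sigma\le-\tau/2$, and
\[
\int_{-\tau}^\tau\frac{e^{-\sigma}\beta^2}{|z|+\beta}\,d\sigma\lesssim\tau\beta^2e^\tau+\beta e^{\tau/2}\le e^{-\tau/2}.
\]
This improves the bound to $|\zeta|\lesssim\tau\omega e^\sigma$. Now use Duhamel's formula for each component, with \eqref{eq:Uj} and Lemma \ref{lem:local}. Since $\tau^3\omega/L=o(a/L)$,
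\begin{equation}\label{eq:mel}
e^{-\tau}\zeta_X(\tau)=o(a/L),\qquad e^{-\tau}\zeta_Y(\tau)=\int_{-\tau}^\tau e^{-\sigma}U_j^Y(\sigma,z(\sigma))\,d\sigma+o(a/L).
\end{equation}
We have $|z|\lesssim ae^{|\sigma|}$, while the packet has area $O(1)$ and lies at distance $\asymp e^{|\sigma|}$ from the origin. Replacing $z(\sigma)$ by $0$ in the integral therefore costs $O(\tau a^2/L)=o(a/L)$.

Up to a sign fixed by the orientation, $U_j^Y(\sigma,0)=(2\pi\lambda_j)^{-1}\int\theta_jX|z|^{-2}$. For a single particle of the packet, $e^{-\sigma}X|z|^{-2}=O(e^{-2\sigma})$ when $\sigma\ge0$. So \eqref{eq:packet} gives
\begin{align*}
\int_{-\tau}^\tau\frac{e^{-\sigma}X}{X^2+Y^2}\,d\sigma
&=\frac1{X_0}\int_{-\tau}^\infty\frac{d\sigma}{1+q^2X_0^{-4}e^{4\sigma}}+o(1)\\
&=\frac{\tau+\log|X_0|-\frac12\log q}{X_0}+o(1).
\end{align*}
We integrate this against $\theta_j(t_j^-)$ in the coordinates $(S,q)=(S_j,q_j)$. By \eqref{eq:clock} and Lemma \ref{lem:boot}, up to errors $O(e^{-\tau})$ the area element is $dS\,dq$, the number $X_0$ depends on $S$ only, and $\theta_j/a=\pm G(S)G'(q)$. The terms independent of $q$ drop out, because $\int G'=0$. The integral in \eqref{eq:mel} is thus
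\[
\pm\frac a{4\pi\lambda_j}\int\frac{G(S)}{X_0(S)}\,dS\int\frac{G(q)}q\,dq+o(a/L).
\]
As $X_0$ has a fixed sign and $|X_0|\asymp1$, this has size $a/L$, and its sign is at our disposal.

At time $\tau$ we therefore have $|Y|\asymp ae^\tau/L$ and $X=o(Y)$, on the side of $e_{j+1}$. Since $|\Psi|\le1$ by \eqref{eq:boot}, the particle lies in $N_{e_{j+1}}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:steer}}
Choose the signs as in Lemma \ref{lem:turn}, and return to the original variables. The particle $z(t)=\varphi_t(z_0)$ starts on $\W$, so $|\psi(z(t))|\le e^{\tau/20}E(t)$. We show by induction that at time $t_j^-$ it lies in $N_{e_j}$, at distance $\asymp r_j$ from $c_j$.

Assume this for some $j<n$. Consider the steady motion along $e_{j+1}$ which was used to define $t_{j+1}^-$. By Lemma \ref{lem:turn}, at time $t_j^+$ its clock differs from that of $z(t)$ by $O(1/L)$. As long as this remains true, the two points have comparable values of $\rho$. For $t_j^+\le t<t_{j+1}^-$, the steady motion satisfies
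\begin{equation}\label{eq:transit}
e^{\tau/20}E(t)\le e^{-\tau}\rho^2 .
\end{equation}
Indeed, where $\rho\ge r_{j+1}$ this follows from the first line of \eqref{eq:env}. Before that, $\rho\ge r_jae^\tau L^{-1}e^{cL(t-t_j^+)}$, and it follows from the second line.

Since $v$ vanishes at $z(t)$, the estimates \eqref{eq:clock}, \eqref{eq:boot} and \eqref{eq:transit} give
\[
d(z(t))\lesssim e^{-\tau}\rho(z(t)),\qquad\Big|\frac d{dt}s(z(t))-1\Big|\lesssim Le^{-\tau}.
\]
The journey lasts $O(\log L)$. So the particle stays in $N_{e_{j+1}}$, and the difference of the clocks changes by $o(1/L)$. This proves the assertion for $j+1$. The same argument on $[0,t_1^-)$ proves it for $j=1$. As $a$ and $r_n$ tend to zero when $L\to\infty$, the proposition follows.\qed

\section{Construction of the web}\label{sec:web}

Let $m$ be a large even integer. We use the conformal coordinates in which $x/m$ is the longitude and $x_3=\tanh(y/m)$. The metric is $m^{-2}J(dx^2+dy^2)$, with $J=\cosh^{-2}(y/m)$. Put $\zeta(y)=m\tanh(y/m)$, so that $\zeta'=J$ and $\zeta''=-2J\zeta/m^2$. For $\eps\in[m^{-1/2},2m^{-1/2}]$ we look for $\psi=w/(\eps m^3)$, with $w$ even and $4\pi$-periodic in $x$. Then
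\begin{equation}\label{eq:scale}
\bar\xi-x_3=\frac{\Delta w}{\eps mJ},\qquad\eps m\,\bar\xi=J^{-1}\Delta w+\eps\zeta,
\end{equation}
where $\Delta$ is now the flat Laplacian.

Fix $\eta_0$ with $\tanh\eta_0>1-\delta$. For $H>0$ and $l=0,1,2$ put
\[
V_H=1+\pi^2/H^2,\qquad\mu_l=(V_H-l^2/4)^{1/2}.
\]
Since $\sqrt3$ is irrational, there are arbitrarily large $H$ with
\begin{equation}\label{eq:H}
1/2\le|\sin(\mu_lH/2)|\le3/4,\qquad l=0,1 .
\end{equation}
We fix such an $H$, large enough for Lemma \ref{lem:lin} below. Then we take $m$ large, and finally two parameters $\vartheta_0$ and $s_0$ small, in this order. Constants do not depend on $m,\vartheta_0,s_0$.

\subsection{An explicit cellular flow}
We define heights $y_i$, functions $\Lambda(y)$ and $b(y)$, and a function
\[
w_0=f(y)\cos x+\eps Z(y).
\]
The functions $\Lambda,b$ are constant on each \emph{strip} $y_i<y<y_{i+1}$, $-N\le i<N$, and on the two \emph{caps} $\pm y>y_N$. The functions $f,Z$ are odd and $C^1$, vanish at $y_i$ for $|i|\le N$, and solve
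\[
f''-f+Vf=0,\qquad Z''+VZ=J(b-\zeta),\qquad V=\Lambda J .
\]
These equations say that $J^{-1}\Delta w_0+\eps\zeta=-\Lambda w_0+\eps b$. By symmetry it is enough to consider $y\ge0$.

\emph{The cap.} Take $\Lambda=V_H/J(m\eta_0)$, and let $f$ be the solution which decays as $y\to\infty$. It has a zero $y_N\in[m\eta_0,m\eta_0+2H]$, and we normalize $f'(y_N)=1$. Here $N$ is the integer part of the quotient of this zero by $H$. We put $y_i=iy_N/N$ for all integers $i$, so that the spacing is $H+O(1/m)$.

We claim that $|f|\lesssim m^{1/3}$ in the cap. Let $V(y_*)=1$. Then $V-1\gtrsim(y_*-y)/m$ on $[y_N,y_*]$, and $f'^2+(V-1)f^2\le1$ there, because $V$ decreases. This gives the claim up to $y_*-m^{1/3}$, and then up to $y_*$ since $|f'|\le1$. Beyond $y_*$, the function $|f|$ decreases.

For the zonal part we take
\[
Z=-\frac{\zeta-\zeta(y_N)}{\Lambda-2m^{-2}},\qquad b=\frac{\Lambda\,\zeta(y_N)}{\Lambda-2m^{-2}}=\zeta(y_N)+O(1/m).
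\]
Thus $Z'(y_N)=O(1)$ and $J^{-1}Z''=O(1/m)$.

\emph{The strips.} We proceed downwards from $i=N-1$ to $i=0$. Let $\Lambda$ be the first Dirichlet eigenvalue of $-f''+f=\Lambda Jf$ on $(y_i,y_{i+1})$. Let $f$ be the eigenfunction with the slope at $y_{i+1}$ already determined. Then $V=V_H+O(1/m)$, and the two end slopes have ratio $-1+O(1/m)$. As $N=O(m)$, we get $|f'(y_i)|\asymp1$.

Let $Z$ solve the Dirichlet problem, which is non-resonant by \eqref{eq:H}. With $\bar y$ the midpoint of the strip, the right-hand side is
\[
J(\bar y)\big(b-\zeta(\bar y)\big)-J(\bar y)^2(y-\bar y),
\]
up to a relative error $O(1/m)$. For $V=V_H$, a constant right-hand side produces opposite end slopes, which are nonzero by \eqref{eq:H}, and $y-\bar y$ produces equal end slopes. So we can choose $b$ to match $Z'(y_{i+1})$. Moreover, for a constant $C_H$, the numbers $e_i=Z'(y_i)-C_HJ(y_i)^2$ satisfy
\[
|e_i+e_{i+1}|\lesssim(1+|e_{i+1}|)/m .
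\]
They are therefore bounded. It follows that $b-\zeta$, $Z$ and $Z/f$ are bounded in $C^1$ on each strip, uniformly in $m$.

We have proved that $|J^{-1}\Delta w_0|\lesssim m^{1/3}$. In $|y|\le y_N+1$, the zero set of $w_0$ consists of the lines $y=y_i$ and of curves $O(\eps)$-close to the lines $\cos x=0$. Call $P$ their crossing points. There is an invertible off-diagonal matrix $Q_P$, with entries of size one, such that
\begin{equation}\label{eq:Q}
\nabla^2w_0(z)=Q_P+O(\eps+|z-P|).
\end{equation}
By Sard's theorem we can choose $\eps$ so that $\pm\eps$ are regular values of $f/Z$ in the open caps. Then $0$ is a regular value of $w_0$ there.

\subsection{The linear problem}
The saddles of $w_0$ are ordinary ones. To make them logarithmic we modify the vorticity, and we need free parameters to keep all the saddles at level zero.

For $-N-2\le i\le N$ and $k\in\mathbb Z$, the function $|w_0|$ has a nondegenerate maximum within $O(\eps)$ of $(k\pi,y_i+H/2)$. Choose smooth $\chi_{i,k}\ge0$, supported near the maximal value, so that
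\[
I_{i,k}=J\,\chi_{i,k}(|w_0|)
\]
has integral one and is supported in a small disc of fixed radius around that point. Here and below, $\chi_{i,k}(\cdot)$ is set to zero outside the unit disc with the same centre. All objects respect the symmetries, so each row has three independent columns: $k=0$, $k=\pm1$ and $k=2$. Put
\[
\vartheta(y)=\vartheta_0e^{-y/8},\qquad r(y)=\vartheta(y)^{2/3},
\]
and let $[\,\cdot\,]_{1/2}$ be the local H\"older seminorm on unit discs.

\begin{lem}\label{lem:lin}
Let $|R|\le1$ be supported in $|y|\le y_N+2H$, with $\int_{B(z,t)}|R|\le\vartheta(y)t^{1/2}$ for all $z=(x,y)$ and $t\le1$. Let $|d_P|\le\vartheta(y_P)$. There are a bounded function $w_1$ and numbers $\alpha_{i,k}$, depending linearly and continuously on the data, such that
\[
\Delta w_1+Vw_1=R+\sum\alpha_{i,k}I_{i,k},\qquad w_1(P)=d_P\quad\text{for every }P .
\]
They satisfy $|\alpha_{i,k}|\lesssim\vartheta(y_i)$ and, for $|y|\le y_N+3H$,
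\[
|w_1|+[w_1]_{1/2}\lesssim\vartheta,\qquad|\nabla w_1|\lesssim r .
\]
On the rest of the sphere, the $C^1$ norm of $w_1$ is at most $C(m)\vartheta_0$.
\end{lem}

The proof is in the Appendix.

\subsection{The nonlinear problem}
The \emph{cells} of $w_0$ are the components of $\{w_0\ne0\}$. To the cell $\Cc$ in strip $i$ and column $k$ we assign the number
\begin{equation}\label{eq:epsC}
\eps_\Cc=5^{-i-N}\eps\quad\text{if }k\equiv0\ (\mathrm{mod}\ 4),\qquad\eps_\Cc=5^{-4N}\eps\quad\text{otherwise}.
\end{equation}
Let $g_\Cc$ be equal to $\eps_\Cc$ on $[0,s_0/2]$, to $\eps$ on $[s_0,r(y_i)^2]$, and to $0$ on $[2r(y_i)^2,\infty)$, with linear interpolation in between. In the caps put $g_\Cc=0$ and $\eps_\Cc=0$. Define
\[
F_\Cc(t)=-\Lambda_\Cc\,t+\eps b_\Cc-\operatorname{sign}(w_0|_\Cc)\,g_\Cc(|t|).
\]

Let $w=w_0+w_1$ be close to $w_0$, and choose a point $P'$ close to each $P$. We give each point $z$ a label $\Cc(z)$, namely the nearest cell on which $w_0$ has the sign of $w(z)$. In a small fixed disc around $P$, where two opposite cells have this sign, we choose between them differently: we take the one on the same side as $z$ of the diagonal through $P'$ which separates them. We want to solve
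\begin{equation}\label{eq:w}
J^{-1}\Delta w+\eps\zeta=F_{\Cc(z)}(w)+\sum\alpha_{i,k}\chi_{i,k}(|w|),\qquad w(P')=0,\quad\nabla w(P')=0 .
\end{equation}
On $\{w=0\}$ we allow any measurable convex combination of the values corresponding to the two signs. This set will turn out to be negligible.

\begin{lem}\label{lem:fix}
Problem \eqref{eq:w} has a solution with $|P'-P|\lesssim r(y_P)$, for which $w_1$ and $\alpha$ obey the bounds of Lemma \ref{lem:lin} multiplied by $\eps$.
\end{lem}

\begin{proof}
Consider the convex set of symmetric triples $(w_1,\alpha,(P'))$, with $w_1$ of class $C^1$ on $|y|\le y_N+3H$, such that
\begin{gather*}
|w_1|+[w_1]_{1/2}\le\vartheta,\qquad|\nabla w_1|\le r,\qquad|\alpha_{i,k}|\le\vartheta(y_i),\\
|P'-P|\le C_1r(y_P),\qquad|w_1(P)|\le C_2r(y_P)^2 .
\end{gather*}
The first equation in \eqref{eq:w} is that of Lemma \ref{lem:lin}, with
\[
R=J\big(F_{\Cc(z)}(w)+\Lambda w-\eps b\big)+\sum\alpha_{i,k}J\big(\chi_{i,k}(|w|)-\chi_{i,k}(|w_0|)\big).
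\]
Define new $w_1$ and $\alpha$ by that lemma, with this $R$ and with $d_P=w_1(P)-w(P')$. Define the new points as $P'-Q_P^{-1}\nabla w(P')$. A fixed point of this map solves \eqref{eq:w}.

By \eqref{eq:Q}, the new points are within $C(\eps C_1+1)r$ of $P$, which determines $C_1$. Next, $d_P=w_1(P)-w_1(P')-w_0(P')=O(r^2)$, which determines $C_2$. In particular $|d_P|\le\eps\vartheta$ when $\vartheta_0$ is small.

The second term of $R$ is $O(\vartheta^2)$. The first vanishes for $|y|\ge y_N+1$. Elsewhere it vanishes unless $|w_0|\le|w_1|+Cr^2$, or $z$ is within $Cr$ of a point $P$. Let $d_0$ and $\rho_0$ be the distances to $\{w_0=0\}$ and to the points $P$. We have $|w_0|\gtrsim\rho_0d_0$ and $|w_1|\lesssim r^2+\vartheta\rho_0^{1/2}$. So the first term is supported in $\{d_0\lesssim\vartheta\rho_0^{-1/2}\}$, and there it is $O(\eps)$. This set has area $O(\vartheta t^{1/2})$ in any disc of radius $t\le1$.

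Lemma \ref{lem:lin} therefore applies to the data divided by $C\eps$, and the convex set is invariant for large $m$. The image is relatively compact, because $\Delta w_1$ is bounded. Thanks to our convention on $\{w=0\}$, the set-valued map has convex values and a closed graph. The Kakutani--Fan--Glicksberg theorem gives a fixed point.
\end{proof}

\subsection{Proof of Proposition \ref{prop:web}}
Let $w$ be given by Lemma \ref{lem:fix}. By \eqref{eq:scale} and \eqref{eq:w}, $\|\bar\xi-x_3\|_{L^\infty}\lesssim m^{-1/6}$, which is at most $\delta$ for large $m$. Near $\{w_0=0\}$ and outside the discs $B(P',r(y_P))$, we have $|\nabla w-\nabla w_0|\lesssim\eps|\nabla w_0|$. (Note that $\nabla w(P')=0$ forces $|P'-P|\lesssim\eps r$.) So the zero set of $w$ is there a regular curve close to that of $w_0$. It remains to study the discs.

\emph{Step 1. Expansion at a vertex.} Use a complex coordinate $z$ centred at $P'$, and write $r=r(y_P)$. For $|z|\le r$ we have $|\Delta w|\lesssim\eps$ and $\partial_zw=S_*z+O(\eps r)$, where $|S_*|\asymp1$ and $\operatorname{Re}(S_*z^2)$ is a multiple of $xy$. Define
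\[
S(t)=S_*-\frac1{4\pi}\int_{t<|z|<r}\frac{\Delta w}{z^2}\,dx\,dy .
\]
On the disc, $\partial_zw$ is the convolution of $\Delta w$ with $(4\pi z)^{-1}$ plus a holomorphic function. The derivative of the latter is $S_*+O(\eps)$ on $|z|\le r/2$. Expanding the kernel for sources beyond distance $2t$, and using the log-Lipschitz estimate for the others, we get
\begin{equation}\label{eq:exp}
|\partial_zw(z)-\partial_zw(z')-S(t)(z-z')|\lesssim\eps|z-z'|\log\frac{4t}{|z-z'|}
\end{equation}
for $|z|,|z'|\le t\le r/2$. In particular, for $|z|=t\le r$,
\begin{equation}\label{eq:quad}
\partial_zw=S(t)z+O(\eps t),\qquad w=\operatorname{Re}\big(S(t)z^2\big)+O(\eps t^2).
\end{equation}

\emph{Step 2. Growth of $S$.} With $\ell=\log(r/t)$,
\[
\frac{dS}{d\ell}=-\frac1{4\pi}\int_0^{2\pi}\Delta w(te^{i\phi})\,e^{-2i\phi}\,d\phi=O(\eps).
\]
Consider the maximal range of $\ell$ on which $|S|\ge|S_*|/2$ and $|\arg(S/S_*)|\le1/10$. On this range $|S|t^2$ decays exponentially in $\ell$. Let $\ell_1$ be the value where it equals $s_0$; this value is arbitrarily large for small $s_0$.

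By \eqref{eq:quad}, outside a set of angles of measure $O(\eps/|S|)$, the four sectors where $\operatorname{Re}(Sz^2)$ has a sign carry the labels of the four adjacent cells. The integral of $e^{-2i\phi}$ over such a sector is $\pm S/|S|$, with the sign of the cell. Each adjacent strip or cap contributes one cell of each sign, so the terms $\eps(b_\Cc-\zeta(P'))$ cancel. Hence
\[
\frac{dS}{d\ell}=\frac{J(P')}{4\pi}\,g(\ell)\frac S{|S|}+O\Big(\frac{\eps^2}{|S|}\Big)+e(\ell),\qquad\int|e|\,d\ell\lesssim\eps .
\]
Here $g(\ell)\in\{2\eps,4\eps\}$ for $\ell<\ell_1$, while for $\ell>\ell_1$ we have $g(\ell)=g_P$, the sum of the four numbers $\eps_\Cc$. The function $e$ collects the terms of size $O(t)$ and the two transitions of $g_\Cc(|w|)$. The latter contribute $O(\eps)$ near $\ell=0$ and $\ell=\ell_1$, with exponential decay away from these values.

For $\ell\le\ell_1$ it follows that $|S|\ge|S_*|-C\eps+c\eps\ell$. If $s_0$ is small, then $\eps^2/|S(\ell_1)|\le\eps g_P$, and $|S|$ goes on growing at a rate $\gtrsim g_P$. The total variation of $\arg S$ is then $\lesssim\eps+\int\eps^2|S|^{-2}d\ell\lesssim\eps$. So the maximal range is $[0,\infty)$, the argument of $S$ converges, and
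\[
|S|/\ell\to J(P')g_P/(4\pi).
\]

\emph{Step 3. The web.} By \eqref{eq:quad}, the zero set in the disc consists of four arcs, $C^1$ up to $P'$ and meeting at right angles. Also $|\nabla w|\asymp|S|t$, and the direction of $\nabla w$ is $O(\eps)$-close to that of $\nabla\operatorname{Re}(S_*z^2)$. This gives (W2). The label is constant on each component of $\{w\ne0\}$, so \eqref{eq:w} gives (W1). Finally \eqref{eq:exp} gives (W3), with
\[
\kappa(P')=\frac{g_P}{2\pi\eps m}.
\]

\emph{Step 4. The path.} Consider the two vertices near $(\pm\pi/2,y_i)$. One of them, $A_i$, has vertical incoming edges. The other, $B_i$, has horizontal incoming edges. There is a horizontal edge from $A_i$ to $B_i$, and there are vertical edges from $B_i$ to $A_{i\pm1}$. We take the path
\[
B_{-N}\to A_{-N+1}\to B_{-N+1}\to\dots\to A_{N-2}\to B_{N-2}\to A_{N-1}.
\]
By \eqref{eq:epsC}, $A_i$ and $B_i$ have the same rate $\kappa_i$, and $\kappa_{i+1}\le\kappa_i/4$ for $-N<i\le N-2$. The other edge entering $A_i$ comes from $B_{i+1}$. The other edge entering $B_i$ comes from a vertex near $(\pm3\pi/2,y_i)$, whose rate is also at most $\kappa_i/4$. In both cases the left-hand side of \eqref{eq:adm} is at least $4/\kappa_i$, and the right-hand side is at most
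\[
\frac2{\kappa_i}+\sum_{-N<l<i}\frac4{\kappa_l}\le\frac{10}{3\kappa_i}.
\]
So the path is admissible. As $m\to\infty$, the heights of $e_1$ and of $c_n=B_{N-2}$ tend to $-\tanh\eta_0$ and $\tanh\eta_0$ respectively.\qed

\section{Back to the rigid rotation}\label{sec:back}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Propositions \ref{prop:web} and \ref{prop:steer} with $\delta/3$. We obtain a bounded zero-mean $\xi_0$ with $\|\xi_0-x_3\|_{L^\infty}\le\delta$, and a characteristic going from $\{x_3<-1+\delta\}$ to $\{x_3>1-\delta\}$ in a finite time $T$.

Replace $\xi_0$ by $x_3+e^{\epsilon\Delta}(\xi_0-x_3)$, where $\Delta$ is the Laplacian of the sphere. This datum is smooth, has zero mean, and is still within $\delta$ of $x_3$. The corresponding velocities are uniformly log-Lipschitz, and the data converge in $L^1$ as $\epsilon\to0$. By the Arzel\`a--Ascoli theorem and Yudovich's uniqueness theorem, the flows converge uniformly on $[0,T]\times\Sp$. So for small $\epsilon$ the same particle $z$ reaches $\{x_3>1-\delta\}$.

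This particle carries the vorticity $\xi_0(z)\le-1+2\delta$. Since $\xi_T$ is continuous, $\|\xi_T-x_3\|_{L^\infty}\ge2-3\delta$. None of these assertions is affected by passing from \eqref{eq:R} to \eqref{eq:E}.
\end{proof}

\appendix

\section{Solution of the linear problem}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Expand in the modes $\cos(lx/2)$, $l\ge0$. For large $H$ and $m$ we have $0<V\le5/4$ everywhere, and $V=V_H+O(1/m)$ for $|y|\le y_N+5H$.

\emph{Step 1. Solution for a given source.} For $l\ge3$ we have $l^2/4-V\ge l^2/9$, and we take the bounded solution. By the maximum principle its Green function is at most $\frac3{2l}e^{-l|y-y'|/3}$. The sum over $l\ge3$ is
\[
\lesssim e^{-|y-y'|}\big(1+\log^+|y-y'|^{-1}\big).
\]
For $l=0,1,2$ we take the solution which vanishes above the support of the source. In $|y|\le y_N+5H$ and for large $m$, its kernel is at most $CHe^{|y-y'|/32}$. On bounded intervals it is close to $\mu_l^{-1}\sin(\mu_l(y'-y))\mathbf 1_{y<y'}$. These kernels are integrable against the weight $\vartheta$. So a source with local $L^1$ norm $O(\vartheta)$ gives a solution with local $L^2$ norm $O(\vartheta)$.

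By the hypothesis on $R$, its local Newtonian potential has $C^{1/2}$ norm $O(\vartheta)$. The gradient of this potential is $\lesssim r+\sum_t\vartheta t^{-1/2}\lesssim r$, where the sum is over dyadic $t\ge r$. Interior elliptic estimates now give the stated bounds on $w_1$, provided $|\alpha_{i,k}|\lesssim\vartheta(y_i)$.

\emph{Step 2. The equations for $\alpha$.} On each line $y=y_i$, $|i|\le N$, we impose three conditions. Two are the prescribed values at the points $P$ near $x=\pi/2$ and $x=3\pi/2$. The third is the vanishing of the mode $\cos x$. On the span of $1,\cos(x/2),\cos x$ these three functionals are uniformly independent. We pair them with the three coefficients of row $i$.

We also need the modes $l=0,1,2$ to be bounded as $y\to-\infty$. This means that the $l$-th mode of the source is orthogonal to the solution $p_l$ of the homogeneous equation which is bounded at $-\infty$. Normalize $p_l$ to be close to a sinusoid of amplitude one near $y_{-N}$. Then $|p_l|\gtrsim1$ at the mid-height of one of the rows $-N-1$, $-N-2$. For $l=0,1$ this follows from \eqref{eq:H}, and for $l=2$ from the fact that $p_2$ is a multiple of $f$.

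The map from the masses at $x=0,\pm\pi,2\pi$ to the modes $l=0,1,2$ is an invertible discrete cosine transform. For each $l$, take in the row just chosen the combination of bumps whose masses correspond to the mode $l$ alone. The coefficients of these three combinations form a last block of unknowns, to which we give the index $-N-1$.

\emph{Step 3. Invertibility.} Divide the unknowns and the equations of index $i$ by $\vartheta(y_i)$. In this step constants are independent of $H$, provided the bumps are concentrated enough and $m$ is large.

For $i\ge-N$, row $i$ acts on the low modes on the line $y_i$ through the cosine transform followed by the factors $\mu_l^{-1}\sin(\mu_lH/2)$, up to a small error. These factors are bounded away from zero, by \eqref{eq:H} and $\mu_2=\pi/H$. So these blocks, and likewise the last one, have uniformly bounded inverses.

The low modes generated by row $i'$ enter the equations of index $i\ne i'$ only if $i'>i$. Their contribution has norm
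\[
\lesssim He^{(i'-i+1)H/32}e^{-(i'-i)H/8}.
\]
The high modes generated by row $i'$ contribute $\lesssim e^{-|i'-i+1/2|H+|i'-i|H/8}$. The sums of these quantities over $i'$ tend to zero as $H\to\infty$. For large $H$ the system is therefore invertible in $\ell^\infty$, uniformly in $m$. By Step 1 its right-hand side is bounded by a constant depending on $H$. This gives $|\alpha_{i,k}|\lesssim\vartheta(y_i)$.

Near each pole, $w_1$ is a bounded solution of a Helmholtz equation on the punctured sphere. So it extends smoothly, and the last assertion of the lemma follows by linearity.
\end{proof}

\end{document}
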